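\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\ndot}{\left\|\cdot\right\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\lspan}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Density of smooth norms on non-separable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Banach space admits one equivalent Fr\'echet smooth norm, then every equivalent norm on it can be approximated by norms that are both Fr\'echet smooth and locally uniformly rotund. The spaces in question are precisely the Asplund spaces that admit a locally uniformly rotund norm. In weakly compactly generated spaces, non-separable Hilbert spaces among them, we obtain the corresponding density theorem for $C^k$-smooth norms of every order and for polyhedral norms. We also show that $C^\infty$-smooth norms and polyhedral norms are dense on $C(K)$ if $K$ is an ordinal interval or a scattered compact space of countable height.
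\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a real Banach space. All norms on $X$ are understood to be equivalent to the original one. A norm $p$ can be \emph{approximated} by norms of a given kind if, for each $\ep>0$, some norm $q$ of that kind satisfies $p\leq q\leq(1+\ep)p$. A norm is \emph{$C^k$-smooth}, $k\in\N\cup\{\infty\}$, if it is of class $C^k$ away from the origin; for $k=1$ this is the same as Fr\'echet smoothness. It is \emph{polyhedral} if the finite-dimensional sections of its ball are polytopes, and \emph{locally uniformly rotund} (LUR) if $2\n{x}^2+2\n{x_n}^2-\n{x+x_n}^2\to0$ implies $x_n\to x$.

A problem going back to \cite{dgz} asks whether the existence of one $C^k$-smooth norm on $X$ implies that all norms on $X$ can be approximated by $C^k$-smooth norms. For separable $X$ the answer is yes, and likewise for polyhedral norms \cite{dfh96,dfh98,ht}. For $k=1$ it is yes if $X^*$ has a dual LUR norm \cite[Theorem II.4.1]{dgz}. H\'ajek and Proch\'azka \cite{hp} constructed particular LUR, $C^1$-smooth limits of $C^k$-smooth norms on many non-separable spaces. Bible and Smith \cite{bs} solved the problem for $c_0(\Gamma)$, and Smith and Troyanski extended their result as follows.

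\begin{thm}[{\cite[Corollary 3.8 and Theorem 6.3]{st}}]\label{thm_st}
All norms on $X$ can be approximated by $C^\infty$-smooth norms and by polyhedral norms in each of the following cases.
\begin{enumerate}
\item $X$ has a shrinking bounded Markushevich basis whose associated function $\theta$ is finite on $X^*$.
\item $X=C(K)$, where $K$ belongs to a certain family of compact trees of arbitrarily large height.
\end{enumerate}
\end{thm}

Finiteness of $\theta$ is a decay condition on the coordinates of functionals. It fails in Hilbert space, and even in some isomorphically polyhedral Orlicz spaces. The problem is recorded as open for $\ell_2(\omega_1)$ and $C[0,\omega_1]$ in \cite{dhr}, and for $C[0,\omega_1]$ it was open even when $k=1$ \cite[Problem 6.1]{st}.

In this paper we solve the problem for $k=1$ in every Banach space (Theorem \ref{thm_frechet}). For every $k$, and for polyhedral norms, we replace the condition on $\theta$ by the necessary condition that one norm of the required kind exists (Theorem \ref{thm_wcg}). We also enlarge the class in Theorem \ref{thm_st} (2) so as to answer both problems about $C(K)$ spaces posed in \cite{st} (Theorem \ref{thm_CK}). For $k\geq2$ and for polyhedral norms we do not settle the problem in arbitrary Banach spaces. Section \ref{sect_frame} contains the tools, and each of the three remaining sections is devoted to one of these theorems.

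\section{A framework for gluing convex functions}\label{sect_frame}

Write $\Omega$ for the open unit ball of $X$, and $s_W(x)=\sup_{\psi\in W}\psi(x)$ for $W\subseteq X^*$. A convex function is \emph{locally polyhedral} if, near each point, it is the maximum of finitely many continuous affine functions. To treat two cases at once, we let \emph{regular} mean either `of class $C^k$', for a fixed $k$, or `locally polyhedral'. Let $\cS$ be the set of uniform limits on $\Omega$ of regular convex functions on $\Omega$. It is a uniformly closed convex cone containing the continuous affine functions. A convex function $g$ on $X$ is \emph{LUR} if
\[
\inf\{g(x)+g(y)-2g(\tfrac12(x+y)):\n{y-x}\geq r\}>0\qquad(x\in X,\ r>0).
\]
The square of an LUR norm is an LUR function.

\begin{lem}\label{lem_norm}
A norm $p\in\cS$ can be approximated by norms that are regular away from the origin. In the locally polyhedral case these norms are polyhedral. If $p$ is the uniform limit on $\Omega$ of regular LUR functions that are Lipschitz on bounded sets, then the norms can also be taken to be LUR.
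\end{lem}

\begin{proof}
We may assume that $p\geq3\ndot$. Let $g$ be regular and convex with $|g-p|\leq\ep<\frac12$ on $\Omega$. Replacing $g$ by $\frac12(g(x)+g(-x))$, assume that it is even. The Minkowski functional $q$ of $\{g\leq1\}$ satisfies $(1-\ep)q\leq p\leq(1+\ep)q$. As $g(0)<1$, it is regular away from $0$; in the smooth case, apply the Implicit Function Theorem to $g(x/q(x))=1$. Locally polyhedral norms are polyhedral by compactness of finite-dimensional spheres. Finally, if $q(x)=q(x_n)=1$ and $q(x+x_n)\to2$, then $g(\frac12(x+x_n))\to1$, so $x_n\to x$ when $g$ is LUR.
\end{proof}

The next lemma is a form of the usual smoothing of a locally finite maximum (cf.\ \cite{dfh96,hh}). The comparison function $f$ need not be regular.

\begin{lem}\label{lem_max}
Let $f$ and $g_i$, $i\in I$, be continuous convex functions on an open convex subset of a Banach space, and let $\beta_i>0$. Suppose that
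\begin{enumerate}
\item for each $x$ there is $i$ with $g_i(x)\geq f(x)$, and
\item for each $\eta>0$ the sets $\{g_i+\beta_i>f+\eta\}$ form a locally finite family.
\end{enumerate}
Then there is a convex function $g$, with $f<g\leq\sup_i(g_i+\beta_i)$, which near each point has the form $M(g_{i_1},\dots,g_{i_m})$. We can arrange either that every such $M$ is a $C^\infty$ convex function on $\R^m$ whose partial derivatives are non-negative and sum to $1$, or that every $M$ has the form $\max_j(u_j+c_j)$. If the $g_i$ are $w^*$-lower semicontinuous on a dual space, then so is $g$.

If the $g_i$ belong to $\cS$, then some regular convex function lies between $f$ and $\sup_i(g_i+\beta_i)$.
\end{lem}

\begin{proof}
For the second form of $M$, take $g=\sup_i(g_i+\beta_i)$. For the first, let $\vartheta$ be a $C^\infty$ convex function that vanishes precisely on $(-\infty,0]$ and has $\vartheta(1)=1$. Put
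\[
\Phi(x,t)=\sum_{i\in I}\vartheta\big(2(g_i(x)+\beta_i-t)/\beta_i\big),\qquad g(x)=\inf\{t:\Phi(x,t)\leq1\}.
\]
The epigraph of $g$ is $\{\Phi\leq1\}$. It is convex, and it is $w^*$-closed in the dual setting. We have $\sup_i(g_i+\frac12\beta_i)\leq g\leq\sup_i(g_i+\beta_i)$, so $g>f$ by (1). By (2), the sum is locally finite on $\{(x,t):t>f(x)\}$. Thus $\Phi(x,g(x))=1$, and locally $g=M(g_{i_1},\dots,g_{i_m})$, where $M$ is defined by
\[
\sum_{j=1}^m\vartheta\big(2(u_j+\beta_{i_j}-M(u))/\beta_{i_j}\big)=1.
\]
This $M$ is convex and non-decreasing, commutes with the addition of constants, and is $C^\infty$ by the Implicit Function Theorem. For the last assertion, replace $g_i$ by a regular convex function between $g_i$ and $g_i+\frac12\beta_i$, and halve $\beta_i$.
\end{proof}

Taking $\beta_n=\ep/n$ gives the following consequence, the idea of which comes from \cite{dfh96}.

\begin{lem}\label{lem_seq}
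Let $f$ and $g_n\in\cS$, $n\in\N$, be equi-Lipschitz convex functions on $\Omega$. Suppose that $g_n\leq f+\ep$, that $\limsup_n g_n\leq f$ pointwise, and that for each $x$ there is $n$ with $g_n(x)\geq f(x)$. Then $f$ is within $2\ep$ of $\cS$.
\end{lem}

A compact space is \emph{$\sigma$-discrete} if it is a countable union of relatively discrete sets. This property passes to closed subsets and finite products. The weights in the next proof are of the kind used in \cite{hh,fpst14}.

\begin{lem}\label{lem_discrete}
Let $Z$ be a non-empty $\sigma$-discrete compact space. Let $(g_t)_{t\in Z}$ be equi-Lipschitz convex functions on an open convex set, with $t\mapsto g_t(x)$ upper semicontinuous for each $x$. Given $\ep>0$, there are $a(t)\in[0,\ep]$ and $\beta_t\in(0,\ep]$ such that Lemma \ref{lem_max} applies to the functions $g_t+a(t)$ and their maximum $f$. In particular, if every $g_t$ belongs to $\cS$, then so does $\max_tg_t$.
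\end{lem}

\begin{proof}
Partition $Z$ into relatively discrete sets $D_j$, $j\in\N$. The set $D_j'$ of accumulation points of $D_j$ is closed and misses $D_j$. Put $a=\ep\sum_j2^{-j}\mathbf{1}_{D_j'}$, and $\beta_t=2^{-j}\ep$ for $t\in D_j$. Since $a$ is upper semicontinuous, the maximum $f$ is attained, which gives (1).

Suppose that $g_t(x)+a(t)+\beta_t>f(x)+\eta$ for infinitely many $t$. These $t$ have $\beta_t>\eta$, so infinitely many of them lie in one $D_j$, and accumulate at some $u\in D_j'$. The function $a-2^{-j}\ep\mathbf{1}_{D_j'}$ is upper semicontinuous and equals $a$ on $D_j$. Hence $g_u(x)+a(u)\geq f(x)+\eta$, which is absurd. So the families in (2) are point-finite for all $\eta$. As the functions are equi-Lipschitz, they are locally finite.
\end{proof}

Given a Markushevich basis (M-basis) $(e_\gamma,e_\gamma^*)_{\gamma\in\Gamma}$, write $\supp x=\{\gamma:e_\gamma^*(x)\neq0\}$ and $X_F=\overline{\lspan}\{e_\gamma:\gamma\in F\}$. The basis is \emph{strong} if $x\in X_{\supp x}$ for all $x$, and \emph{shrinking} if the $e_\gamma^*$ span a norm-dense subspace of $X^*$.

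\begin{lem}\label{lem_basis}
Let $X$ have an M-basis and let $W\subseteq X^*$ be bounded. Suppose that a countable set $W_F\subseteq W$ is assigned to each finite $F\subseteq\Gamma$, so that for each $x$ there are a finite $F\subseteq\supp x$ and $\psi\in W_F$ with $\psi(x)=s_W(x)$. Then $s_W\in\cS$.
\end{lem}

\begin{proof}
Normalize so that $\|e_\gamma^*\|=1$; then $(e_\gamma^*(x))_\gamma\in c_0(\Gamma)$. We may assume that the sets $W_F=\{\psi_{F,j}:j\in\N\}$ are non-empty and increase with $F$. For $n=(m,q,j)\in\N^3$ and $|F|\leq m$, set
\[
\ell_{n,F}(x)=\sum_{\gamma\in F}\big(|e_\gamma^*(x)|-1/q\big),\qquad b_n=\max_{|F|\leq m}\ell_{n,F}.
\]
If $\ell_{n,F}(x)>b_n(x)-1/(2q)$, then comparison with $F\setminus\{\gamma\}$ gives $|e_\gamma^*(x)|>1/(2q)$ for all $\gamma\in F$. So, for fixed $n$, the sets $\{\ell_{n,F}>b_n-1/(2q)\}$ form a locally finite family. By Lemma \ref{lem_max}, each $\ell_{n,F}$ is in $\cS$, and then so is $b_n$. Also $0\leq b_n\leq m$ on $\Omega$.

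Choose $\lambda_n>0$ with $\sum_nm\lambda_n\leq\ep$, and put $f=s_W+\sum_n\lambda_nb_n$ and
\[
g_{n,F}=\psi_{F,j}+\lambda_n\ell_{n,F}+\sum_{n'\neq n}\lambda_{n'}b_{n'}\in\cS,\qquad\beta_{n,F}=\lambda_n/(2q).
\]
Since $g_{n,F}\leq f-\lambda_n(b_n-\ell_{n,F})$ and $\lambda_n\to0$, condition (2) of Lemma \ref{lem_max} holds. Given $x$, take $q$ so large that, with $F=\{\gamma:|e_\gamma^*(x)|>1/q\}$, some $\psi_{F,j}$ satisfies $\psi_{F,j}(x)=s_W(x)$. Then $g_{n,F}(x)=f(x)$ for any $m\geq|F|$, which gives (1). Thus $s_W$ is within $2\ep$ of $\cS$.
\end{proof}

\section{Approximation by Fr\'echet smooth norms}

\begin{thm}\label{thm_frechet}
The following statements about a Banach space $X$ are equivalent.
\begin{enumerate}
\item $X$ admits a Fr\'echet smooth norm.
\item $X$ is an Asplund space and admits an LUR norm.
\item Every norm on $X$ can be approximated by norms that are both Fr\'echet smooth and LUR.
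\end{enumerate}
\end{thm}

Haydon proved that (1) and (2) are equivalent for spaces of continuous functions on trees \cite{h99}, and that $X$ admits an LUR norm if $X^*$ has a dual LUR norm \cite{h08}. In the latter case (3) follows from \cite{fzz}. Whether (1) always yields an LUR norm is asked in \cite{motv}, and whether the two kinds of norm can always be combined is asked in \cite[Question 2]{bg}.

We use two published results. The first is due to Molt\'o, Orihuela and Troyanski \cite{mot}; see also \cite{raja}. It says that $X$ admits an LUR norm if, for each $\ep>0$, we can write $X=\bigcup_nE_n$ so that each $x\in E_n$ lies in an open half-space $H$ with $\diam(H\cap E_n)<\ep$. The second is the selection theorem of Jayne and Rogers \cite{jr}; see also \cite[Section I.4]{dgz}. It implies that the subdifferential of a continuous convex function on an Asplund space has a selector that is the pointwise norm limit of a sequence of norm-continuous maps.

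Call a family of sets \emph{separated} if the distances between its distinct members have a positive lower bound. We recall from the proof of Stone's theorem that every open cover $(U_\xi)$ of a metric space is refined by a cover made up of countably many separated families. Indeed, well-order the cover and take the sets $\{x:B(x,1/n)\subseteq U_\xi\}\setminus\bigcup_{\zeta<\xi}U_\zeta$.

The first two steps below are versions of known facts about $\sigma$-slicely continuous maps \cite{motv}. The third iterates them in the manner of the Chebyshev greedy algorithm \cite{tem}.

\begin{prop}\label{prop_LUR}
If $\ndot$ is Fr\'echet smooth, then $X$ admits an LUR norm.
\end{prop}

\begin{proof}
Let $J(x)\in S_{X^*}$ be the derivative of the norm at $x\neq0$. For $\eta\in(0,1]$, call a family $(A_i)$ of subsets of $B_X$ \emph{$\eta$-isolated} if there are continuous convex functions $\ell_i$ on $X$, with $|\ell_i|\leq1$ on $B_X$, such that
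\[
\ell_i\geq\ell_j+\eta\quad\text{on }A_i\qquad(j\neq i).
\]
Call a family \emph{$\sigma$-isolated} if it is a countable union of families that are each $\eta$-isolated for some $\eta$.

\emph{Step 1.} If $(A_i)_i$ is $\sigma$-isolated and $(A_{ij})_j$ is $\sigma$-isolated for each $i$, then $(A_i\cap A_{ij})_{i,j}$ is $\sigma$-isolated. After a countable splitting, we may suppose that $(A_i)$ is $\eta$-isolated by functions $\ell_i$, and that each $(A_{ij})_j$ is $\eta'$-isolated by functions $\ell_{ij}$, with $\eta'$ independent of $i$. Then the functions $\frac12(\ell_i+\frac14\eta\ell_{ij})$ show that the intersections are $\frac18\eta\eta'$-isolated.

\emph{Step 2.} For each $y\in X$ there are a $\sigma$-isolated cover $\mathcal{B}_y$ of $B_X$ and vectors $z_B\in B_X$, $B\in\mathcal{B}_y$, such that
\begin{equation}\label{eqn_z}
J(x-y)(z_B)>\tfrac12\qquad(x\in B\setminus\{y\}).
\end{equation}
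To see this, cover $S_{X^*}$ by countably many separated families of non-empty sets of diameter less than $\frac14$. Let $(D_i)$ be one of these families, with mutual distances at least $\kappa$. Let $A_{i,n}$ consist of those $x\in B_X\setminus\{y\}$ for which $J(x-y)\in D_i$ and
\[
\psi(x-y)\leq\n{x-y}-1/n\quad\text{whenever }\psi\in S_{X^*}\text{ and }\n{\psi-J(x-y)}\geq\kappa.
\]
For fixed $n$, the functions $s_{D_i}(\cdot-y)/(1+\n{y})$ isolate $(A_{i,n})_i$. By \v{S}mulyan's lemma, all these families together cover $B_X\setminus\{y\}$. For each $D_i$ there is a unit vector $z$ with $\psi(z)>\frac12$ for all $\psi\in D_i$. It remains to add the set $\{y\}\cap B_X$ to the cover.

\emph{Step 3.} We define \emph{cells} $(A,Y)$, where $A\subseteq B_X$ and $Y$ is a countable $\mathbb{Q}$-linear subspace of $X$. The cell of order $0$ is $(B_X,\{0\})$. If $(A,Y)$ has order $n$, then $(A\cap B,Y+\mathbb{Q}z_B)$ is a cell of order $n+1$ for each $y\in Y$ and $B\in\mathcal{B}_y$. By Step 1 and induction, the first coordinates of all the cells form a $\sigma$-isolated family.

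Fix $x\in B_X$ and choose successive cells $(A_n,Y_n)$ with $x\in A_n$. As each $Y_n$ is countable, we can arrange that every element of $Y=\bigcup_nY_n$ serves as $y$ at some stage. We claim that $x\in\overline{Y}$. Otherwise $y\mapsto\n{x-y}$ is a $C^1$ function on $\overline{Y}$ that is bounded below. By Ekeland's principle, its derivative has norm less than $\frac12$ at some point, and by continuity at some $y\in Y$. So the restriction of $J(x-y)$ to $\overline{Y}$ has norm less than $\frac12$. This contradicts (\ref{eqn_z}), because the relevant $z_B$ belongs to $Y$.

Given $\ep>0$, it follows that the sets $A\cap B(y,\ep/3)$, where $(A,Y)$ is a cell and $y\in Y$, form a $\sigma$-isolated cover of $B_X$ by sets of diameter less than $\ep$.

\emph{Step 4.} Let $(A_i)$ be an $\eta$-isolated part of this cover. For $m\in\mathbb{Z}$, put
\[
E_m=\bigcup_i\{x\in A_i:m\eta/2\leq\ell_i(x)<(m+1)\eta/2\}.
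\]
Given $x\in E_m\cap A_i$, let $\ell\leq\ell_i$ be a continuous affine function with $\ell(x)=\ell_i(x)$, and let $H=\{\ell>(m-1)\eta/2\}$. Then $x\in H$. On $E_m\cap A_j$, $j\neq i$, we have $\ell\leq\ell_j-\eta<(m-1)\eta/2$, so $H\cap E_m\subseteq A_i$. Since $H$ is either an open half-space or all of $X$, this verifies the covering condition of \cite{mot} on $B_X$. By scaling, it holds on $X$.
\end{proof}

We turn to the construction of smooth functions. Write
\[
\Delta g(x,v)=g(x+v)+g(x-v)-2g(x).
\]
Call a continuous convex function $g$ \emph{$\ep$-smooth} if $\limsup_{v\to0}\Delta g(x,v)/\n{v}\leq\ep$ for every $x$. If this holds for all $\ep>0$, then $g$ is Fr\'echet differentiable, and hence $C^1$. Recall that $\Delta g(x,tv)/t$ is non-decreasing in $t>0$.

\begin{prop}\label{prop_fine}
Let $f$ be a continuous convex LUR function on an Asplund space $X$, let $\omega:X\to(0,\infty)$ be continuous, and let $\ep>0$. Then there is an $\ep$-smooth convex function $g$ with $f\leq g\leq f+\omega$.
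\end{prop}

\begin{proof}
Let $u=\lim_ju_j$ be a Jayne--Rogers selector of $\partial f$. For each $j$, cover $X$ by countably many separated families of sets on which $u_j$ oscillates by at most $\ep/4$. Intersect these sets with $\{\n{u-u_j}\leq\ep/8\}$. In this way we cover $X$ by countably many separated families $\mathcal{A}_n$ of non-empty sets $A$ with $\diam u(A)\leq\ep/2$.

After further countable splittings, we may suppose that there are $r_n>0$ and $\beta_n\in(0,1/n)$ such that distinct members of $\mathcal{A}_n$ are at least $3r_n$ apart and, for $x\in A\in\mathcal{A}_n$,
\begin{align}
\omega(y)&\geq\beta_n&&\text{if }\n{y-x}<r_n,\label{eqn_near}\\
f(x)+f(y)-2f(\tfrac12(x+y))&\geq\beta_n&&\text{if }\n{y-x}\geq r_n.\label{eqn_far}
\end{align}
Put $\ell_x(y)=f(x)+u(x)(y-x)$ and $g_A=\sup_{x\in A}\ell_x$. Then $g_A\leq f$, with equality on $A$. Moreover, $g_A$ differs from a linear functional by an $\ep/2$-Lipschitz function, so it is $\ep$-smooth.

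Suppose that $A\in\mathcal{A}_n$ and $g_A(y)+\beta_n>f(y)$. For some $x\in A$ we have
\[
f(x)+f(y)-2f(\tfrac12(x+y))\leq f(y)-\ell_x(y)<\beta_n,
\]
so $\n{y-x}<r_n$ by (\ref{eqn_far}). Therefore the sets $\{g_A+\beta_n>f\}$, $A\in\mathcal{A}_n$, form a separated family. Also $g_A+\beta_n\leq f+\omega$ everywhere, by (\ref{eqn_near}). Since $\beta_n\to0$, Lemma \ref{lem_max} gives a convex function $g$ between $f$ and $f+\omega$ that is locally of the form $M(g_{A_1},\dots,g_{A_m})$ with $M$ smooth. The $g_A$ are Lipschitz, so
\[
\Delta g(x,v)=\sum_{j=1}^m\partial_jM\cdot\Delta g_{A_j}(x,v)+o(\n{v}).
\]
The coefficients $\partial_jM$ are non-negative and sum to $1$, so $g$ is $\ep$-smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_frechet}]
Spaces with Fr\'echet smooth norms are Asplund \cite[Section II.5]{dgz}, so (1) implies (2) by Proposition \ref{prop_LUR}. Clearly (3) implies (1).

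Assume (2). Let $\ndot$ be LUR, let $h=\ndot^2$, let $p$ be any norm, and let $\ep\in(0,1)$. The functions $m_j(z)=\inf_{\n{v}=1/j}\Delta h(z,v)$ are continuous. They are positive because, by convexity,
\[
\Delta h(z,v)\geq h(z)+h(z+v)-2h(z+\tfrac12v).
\]
Put $\lambda_j=2^{-j}\ep$, $g_0=p$ and $\omega_1=\min\{\ep,\frac14\lambda_1m_1\}$. Given $g_{j-1}$ and $\omega_j$, Proposition \ref{prop_fine} yields a $2^{-j}$-smooth convex function $g_j$ with
\[
g_{j-1}+\lambda_jh\leq g_j\leq g_{j-1}+\lambda_jh+\omega_j.
\]
It is bounded, and hence Lipschitz, on bounded sets.

To define $\omega_{j+1}$, let $\rho(x)$ be the largest $r\leq1$ such that $\Delta g_j(x,v)\leq2^{1-j}\n{v}$ whenever $\n{v}\leq r$. For each $x$ there is $r\in(0,1]$ with $\Delta g_j(x,v)\leq\frac32\cdot2^{-j}r$ whenever $\n{v}=r$. By the Lipschitz property, $\rho\geq r$ near $x$. Therefore $\rho_j(x)=\inf_y(\rho(y)+\n{x-y})$ is positive, $1$-Lipschitz and at most $\rho(x)$. Set
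\[
\omega_{j+1}=\min\{\tfrac12\omega_j,\ 2^{-j}\rho_j,\ \tfrac14\lambda_{j+1}m_{j+1}\}.
\]

The $g_j$ converge uniformly on bounded sets to a convex function $g$, and
\begin{equation}\label{eqn_limit}
g=g_j+\lambda_jh+e_j,\qquad0\leq e_j\leq2\omega_{j+1}\qquad(j\geq0).
\end{equation}
In particular, $p\leq g\leq p+\ep h+2\ep$.

Fix $x$ and $j\geq1$, and let $\n{v}=r=\rho_j(x)$. Then $\rho_j(x\pm v)\leq2r$, so $e_j(x\pm v)\leq2^{2-j}r$. Also $\Delta h(x,v)\leq(4\n{x}+2)r$. By (\ref{eqn_limit}),
\[
\Delta g(x,v)\leq2^{-j}(12+4\n{x})\n{v}.
\]
By convexity the same inequality holds for all smaller $v$. As $j$ is arbitrary, $g$ is $C^1$.

Next, let $\n{v}\geq1/j$, so that $\Delta h(z,v)\geq m_j(z)$. Using (\ref{eqn_limit}) with $j-1$ in place of $j$, we get
\[
\Delta g(z,v)\geq2\lambda_j\Delta h(z,v)-4\omega_j(z)\geq\lambda_j\Delta h(z,v).
\]
Taking $z=\frac12(x+y)$ and $v=\frac12(x-y)$, we see that $g$ is LUR. Now (3) follows from Lemma \ref{lem_norm}.
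\end{proof}

\section{Weakly compactly generated spaces}

We work in the class of weakly Lindel\"of determined (WLD) spaces. It contains all weakly compactly generated spaces, and hence all spaces with a shrinking M-basis. Every WLD space has a strong M-basis, and every WLD Asplund space has a shrinking M-basis \cite[Chapters 5 and 6]{hmvz}.

\begin{thm}\label{thm_wcg}
Let $X$ be a WLD space and let $k\in\N\cup\{\infty\}$.
\begin{enumerate}
\item If $X$ admits a $C^k$-smooth norm, then every norm on $X$ can be approximated by $C^k$-smooth norms.
\item If $X$ admits a polyhedral norm, then every norm on $X$ can be approximated by polyhedral norms and by $C^\infty$-smooth norms.
\end{enumerate}
\end{thm}

In view of Theorem \ref{thm_frechet}, we assume that $k\geq2$. The proof rests on the fact that certain infimal convolutions lose no regularity. We write $G^*$ for the convex conjugate of $G$.

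\begin{lem}\label{lem_conv}
Let $G$ be a regular Lipschitz convex function on $X$. Let $\Theta:X^*\to\R$ be convex and $w^*$-lower semicontinuous. Suppose that, in a norm neighbourhood of each point, $\Theta(\psi)=M(\psi(u_1),\dots,\psi(u_m))$ for some $u_i\in X$ and some regular convex $M$ on $\R^m$. Then
\[
g(x)=\max_{\psi\in X^*}\big(\psi(x)-G^*(\psi)-\Theta(\psi)\big)
\]
is a regular convex function.
\end{lem}

\begin{proof}
The domain of $G^*$ is bounded, so the maximum is attained, and every maximizer belongs to $\partial g(x)$. Fix $x$ and a maximizer $\psi_0$.

Consider the smooth case. Near $\psi_0$ write $\Theta=M\circ U^*$, where $U:\R^m\to X$ is linear, and put $a_0=\nabla M(U^*\psi_0)$. As $\Theta'(\psi_0)=Ua_0$, convexity shows that $\psi_0$ maximizes $\psi(x-Ua_0)-G^*(\psi)$. That is, $\psi_0=G'(x-Ua_0)$. So $(x,a_0)$ solves
\[
a-\nabla M\big(U^*G'(y-Ua)\big)=0.
\]
The derivative of the left side with respect to $a$ is $I+\nabla^2M\cdot U^*G''U$. It is invertible, since a product of two positive semidefinite matrices has non-negative eigenvalues. Hence there is a $C^{k-1}$ solution $a(y)$ near $x$, with $a(x)=a_0$.

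The functional $\psi_y=G'(y-Ua(y))$ is close to $\psi_0$, so $\Theta'(\psi_y)=Ua(y)$. Thus $\psi_y$ maximizes both $\psi(y-Ua(y))-G^*(\psi)$ and $\psi(Ua(y))-\Theta(\psi)$, and therefore their sum. So $y\mapsto\psi_y$ is a $C^{k-1}$ selection of $\partial g$ near $x$, and $g$ is $C^k$ there.

Now consider the locally polyhedral case. Given a finite set $F$ of affine minorants $\psi\mapsto\psi(u_i)-b_i$ of $\Theta$, where $u_i\in X$, let $\Theta_F$ be their maximum. Define $g_F\geq g$ using $\Theta_F$ in place of $\Theta$. By the minimax theorem,
\[
g_F(y)=\min\Big\{G\Big(y-\sum\lambda_iu_i\Big)+\sum\lambda_ib_i:\lambda_i\geq0,\ \sum\lambda_i=1\Big\}.
\]
Near any compact set, $G$ is a maximum of finitely many affine functions. So $g_F$ is locally polyhedral.

Choose $F$ with $\Theta_F=\Theta$ near $\psi_0$. Then $\psi_0$ is a local, and hence global, maximizer for $g_F(x)$, giving $g_F(x)=g(x)$. As $\partial g_F(x)$ is norm compact, there is a finite $H\supseteq F$ with $\Theta_H=\Theta$ on $\partial g_F(x)$. We have $g\leq g_H\leq g_F$, with equality at $x$. Hence $\partial g_H(y)\subseteq\partial g_H(x)\subseteq\partial g_F(x)$ for $y$ near $x$. For such $y$, the functions $\Theta$ and $\Theta_H$ agree at the maximizers for $g_H(y)$, so $g(y)=g_H(y)$.
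\end{proof}

\begin{prop}\label{prop_shrinking}
If $X$ has a shrinking M-basis and $\ndot$ is regular away from the origin, then every norm $p$ on $X$ belongs to $\cS$.
\end{prop}

\begin{proof}
Let $C$ be the dual ball of $p$, and let $\delta>0$. Normalize so that $\n{e_\gamma}=1$. Put $\Gamma_n=\{\gamma:\|e_\gamma^*\|\leq n\}$, and let $Q_n$ be increasing finite sets containing $0$, with union $\mathbb{Q}$. The sets
\[
Y_n=\Big\{\sum_{i=1}^na_ie_{\gamma_i}:a_i\in Q_n,\ \gamma_i\in\Gamma\Big\},\qquad Z_n=\Big\{\sum_{i=1}^na_ie^*_{\gamma_i}:a_i\in Q_n,\ \gamma_i\in\Gamma_n\Big\}
\]
increase, and their unions are norm dense in $X$ and $X^*$, respectively. Add a point at infinity to $\Gamma$ and to $\Gamma_n$, and send it to $0$. This exhibits $Y_n$ and $Z_n$ as continuous images of $\sigma$-discrete compact spaces, in the weak and $w^*$-topologies respectively.

Let $W_n=Z_n\cap(C+\delta B_{X^*})$. Applying Lemmas \ref{lem_discrete} and \ref{lem_max} on $X$, we get a regular convex function $P_n$ with $s_{W_n}\leq P_n\leq s_{W_n}+\delta/n$. Composing $\ndot$ with a suitable convex function that is constant near $0$, we get a regular convex function $N_n$ with $\ndot\leq N_n\leq\ndot+1/n$. Then $G_n=P_n+\delta N_n$ satisfies
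\begin{equation}\label{eqn_G}
G_n\leq p+2\delta\ndot+2\delta/n.
\end{equation}
Moreover, each $\psi\in C$ is within $\delta$ of $W_n$ for large $n$, and then $G_n^*(\psi)\leq0$.

Next apply the same two lemmas on $X^*$, to the functions $\psi\mapsto\psi(y)-p(y)$, $y\in Y_n$. This is legitimate because $p$ is weakly lower semicontinuous. We get a function $\Theta_n$, as in Lemma \ref{lem_conv}, with
\[
0\leq\Theta_n(\psi)-\max_{y\in Y_n}(\psi(y)-p(y))\leq\delta/n.
\]
In particular, $\Theta_n\geq0$ everywhere and $\Theta_n\leq\delta/n$ on $C$. By Lemma \ref{lem_conv}, the convex functions
\[
g_n(x)=\delta/n+\max_{\psi\in X^*}\big(\psi(x)-G_n^*(\psi)-\Theta_n(\psi)\big)
\]
are regular. By (\ref{eqn_G}), they are equi-Lipschitz and $g_n\leq p+5\delta$ on $\Omega$.

Given $x$, choose $\psi\in C$ with $\psi(x)=p(x)$. This choice shows that $g_n(x)\geq p(x)$ for large $n$. If $y\in Y_n$, then $\psi(y)-\Theta_n(\psi)\leq p(y)$ and $-G_n^*(\psi)\leq G_n(0)\leq2\delta/n$ for all $\psi$. So $g_n(y)\leq p(y)+3\delta/n$, and by density $\limsup_ng_n\leq p$. By Lemma \ref{lem_seq}, $p$ is within $10\delta$ of $\cS$.
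\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_wcg}]
In case (1) the space is Asplund, so it has a shrinking M-basis. Apply Proposition \ref{prop_shrinking} and Lemma \ref{lem_norm}.

In case (2), let $\ndot$ be polyhedral and fix a strong M-basis. For finite $F\subseteq\Gamma$, choose a finite set $W_F\subseteq B_{X^*}$ with $s_{W_F}=\ndot$ on $X_F$. Let $x\neq0$ and $Y=X_{\supp x}$, so that $x\in Y$. Fonf's structure theorem \cite{fonf} states that the unit sphere of a polyhedral Banach space is covered by faces having non-empty interior in their supporting hyperplanes. So there is $\chi\in S_{Y^*}$ that agrees with $\ndot$ at $x$ and on a non-empty open subset $O$ of $Y$.

Choose a finite $F\subseteq\supp x$, a point $y\in O\cap X_F$, and $\psi\in W_F$ with $\psi(y)=\n{y}$. Then $\psi\leq\chi$ on $O$, with equality at $y$. Hence $\psi=\chi$ on $Y$, and $\psi(x)=\n{x}$. By Lemma \ref{lem_basis}, $\ndot\in\cS$ for either meaning of regularity. Thus $X$ admits both a $C^\infty$-smooth norm and a locally polyhedral norm, and we finish as in case (1).
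\end{proof}

A space that has a $C^2$-smooth norm and does not contain $c_0$ is superreflexive \cite{fwz}. Combining Theorems \ref{thm_frechet} and \ref{thm_wcg}, we obtain the following.

\begin{cor}
Let $k\in\N\cup\{\infty\}$. If $X$ admits a $C^k$-smooth norm and contains no copy of $c_0$, then every norm on $X$ can be approximated by $C^k$-smooth norms. In particular, $C^\infty$-smooth norms are dense on every Hilbert space.
\end{cor}

\begin{example}
Let $M$ be a non-degenerate Orlicz function satisfying Leung's condition, namely $M(t/L)/M(t)\to0$ as $t\to0$ for some $L>1$. Then $h_M(\Gamma)$ admits a polyhedral norm \cite[Corollary 25]{fpst08}. It contains no copy of $\ell_1$, so its unconditional basis is shrinking, and Theorem \ref{thm_wcg} (2) applies. Finiteness of $\theta$ is a strictly stronger requirement on $M$ \cite[Theorem 5.3 and Example 5.6]{st}.
\end{example}

\section{Two classes of $C(K)$ spaces}

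Throughout this section $K$ is a scattered compact space and $X=C(K)$, so that $X^*=\ell_1(K)$. We write $K^{(\xi)}$ for the Cantor--Bendixson derivatives. A family $\mathcal{V}$ of subsets of $K$ is a \emph{VC class} if, for some $d$, there is no $d$-element set all of whose subsets are traces of members of $\mathcal{V}$.

\begin{thm}\label{thm_CK}
Every norm on $C(K)$ can be approximated by $C^\infty$-smooth norms and by polyhedral norms in each of the following cases.
\begin{enumerate}
\item $K^{(\omega_1)}$ is empty.
\item The indicator functions of some VC class of clopen sets span a dense subspace of $C(K)$, and either $K$ is $\sigma$-discrete or $C(K)$ has a strong M-basis.
\end{enumerate}
\end{thm}

Case (1) answers \cite[Problem 6.5]{st}, which concerns spaces with $K^{(3)}=\varnothing$. Call a bounded set $W\subseteq X^*$ \emph{tame} if it is empty or $s_W\in\cS$. We must show that all dual balls are tame.

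\begin{lem}\label{lem_atoms}
Suppose that $K$ is $\sigma$-discrete or $C(K)$ has a strong M-basis. Let $m\in\N$. Then every bounded set $W$ of measures having at most $m$ atoms is tame.
\end{lem}

\begin{proof}
By rounding, we may suppose that the masses belong to a finite set $Q\ni0$. By taking closures, we may suppose that $W$ is a $w^*$-continuous image of a closed subset of $K^m\times Q^m$. If $K$ is $\sigma$-discrete, apply Lemma \ref{lem_discrete}.

Otherwise, note that $W$ is scattered and $w^*$-compact. Given a non-empty closed $V\subseteq W$, let $V^\sharp$ be the set of points of $V$ whose Cantor--Bendixson rank in $W$ is greatest. It is finite and non-empty. For finite $F\subseteq\Gamma$, the restrictions of the elements of $W$ to $X_F$ form a scattered metrizable compact set, which is countable. Let $W_F$ be the union of the sets $V^\sharp$, as $V$ runs over the fibres of this restriction map.

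Given $x$, take $\phi\in W$ with $\phi(x)=s_W(x)$, and finite sets $F_n$ increasing to $\supp x$. The fibres $V_n$ containing $\phi$ decrease, so their greatest ranks are eventually constant. From then on the finite sets $V_n^\sharp$ decrease, and so have a common point $\psi$. This $\psi$ agrees with $\phi$ on every $X_{F_n}$, and hence at $x$. Now apply Lemma \ref{lem_basis}.
\end{proof}

Let $\mathcal{D}$ be the family of intersections of finitely many (at least one) closed balls $B(\phi,\delta)\subseteq X^*$ with finitely supported centres.

\begin{lem}\label{lem_balls}
Let $K$ be $\sigma$-discrete, and let $T_n$ be $w^*$-closed convex sets decreasing to a bounded set $C$. Suppose that, for arbitrarily small $\delta>0$, the set $T_n\cap B(\phi,\delta)$ is tame for all $n$ and all finitely supported $\phi$. Then $C$ is tame.
\end{lem}

\begin{proof}
Suppose that $C\neq\varnothing$ and fix such a $\delta$. Let $Q_n\ni0$ be finite sets increasing to $\mathbb{Q}$. For $t=(t_i,a_i)_{i\leq n}\in(K\times Q_n)^n$, put $\phi_t=\sum_ia_i\delta_{t_i}$. The set $Z_n$ of those $t$ for which $B(\phi_t,\delta)$ meets $C$ is closed, and is non-empty for large $n$. For such $n$, let
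\[
g_n=\max_{t\in Z_n}s_{T_n\cap B(\phi_t,\delta)}.
\]
By $w^*$-compactness, these support functions depend upper semicontinuously on $t$. So $g_n\in\cS$ by Lemma \ref{lem_discrete}.

Now $g_n$ is dominated by the support function of $T_n\cap(C+2\delta B_{X^*})$, which is at most $s_C+2\delta$ on $\Omega$ and decreases to $s_C$. Each $\psi\in C$ lies in some $B(\phi_t,\delta)$, $t\in Z_n$, and then $g_n\geq\psi$. By Lemma \ref{lem_seq}, $s_C$ is within $4\delta$ of $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_CK} (1)]
By compactness, some derivative of countable order is empty, so $K$ is $\sigma$-discrete. Let $I_\xi$ be the space of functions in $X$ that vanish on $K^{(\xi)}$. We prove the following statement by induction on $\xi<\omega_1$.
\begin{quote}
Let $E\subseteq X$ be a finite-dimensional subspace, let $D\in\mathcal{D}$, and let $T$ be a $w^*$-closed convex set with $T+(I_\xi+E)^\perp=T$. Then $C=D\cap T$ is tame.
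\end{quote}
Once $K^{(\xi)}=\varnothing$, this applies to every dual ball, and Lemma \ref{lem_norm} completes the proof. We may suppose that $C\neq\varnothing$. Note that $C=D\cap(C+(I_\xi+E)^\perp)$.

Let $\xi=0$, so that $I_0=\{0\}$. Let $F$ be a finite set supporting the centres of the balls that define $D$. Take $\psi\in C$ and $x\in X$, and let $\nu$ be the part of $\psi$ carried by $K\setminus F$. In finite dimensions, a countable convex combination of points lies in their convex hull. So, by Carath\'eodory's theorem, some measure $\nu'$ on $K\setminus F$ with at most $\dim E+2$ atoms agrees with $\nu$ on $E+\R x$ and has $\n{\nu'}\leq\n{\nu}$. Then $\psi-\nu+\nu'$ belongs to $C$ and agrees with $\psi$ at $x$. Hence $C$ is tame by Lemma \ref{lem_atoms}.

If $\xi$ is a limit ordinal, take $\xi_n$ increasing strictly to $\xi$. Then $\bigcup_nI_{\xi_n}$ is dense in $I_\xi$. By compactness, the sets $D\cap(C+(I_{\xi_n}+E)^\perp)$ decrease to $C$. Apply Lemma \ref{lem_balls} and the inductive hypothesis.

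Finally, let $\xi=\zeta+1$. Put $Y=I_\zeta+E$ and $\Gamma=K^{(\zeta)}\setminus K^{(\xi)}$. For $t\in\Gamma$, let $e_t$ be the indicator function of a clopen set that meets $K^{(\zeta)}$ precisely in $t$. Then $Y$ and the $e_t$ span a dense subspace of $I_\xi+E$, and $\nu(e_t)=\nu(\{t\})$ for $\nu\in Y^\perp$. For finite $F\subseteq\Gamma$, define
\[
d_F(\psi)=\min\Big\{\n{\psi-\chi-\nu}+\sum_{t\in F}|\nu(e_t)|:\chi\in C,\ \nu\in Y^\perp\Big\}.
\]
This function is convex, $1$-Lipschitz and $w^*$-lower semicontinuous. It is invariant under translation by the annihilator of $Y+\lspan\{e_t:t\in F\}$. The $w^*$-closed convex sets
\[
R_n=\{\psi:d_F(\psi)\leq(|F|+1)/n^2\text{ whenever }|F|\leq n\}
\]
decrease to the common zero set of the $d_F$. By compactness, that set is $C+(I_\xi+E)^\perp$.

Fix $n$, put $\kappa=1/n^2$, and let $\delta\leq\kappa/4$. We claim that, on any ball $B(\phi,\delta)$, finitely many of the inequalities defining $R_n$ imply all the others. For each $H$, let $\nu_H$ occur in a minimizer for $d_H(\phi)$. Let $\mathcal{F}$ be the smallest family containing $\varnothing$ such that $H\cup\{t\}\in\mathcal{F}$ whenever $H\in\mathcal{F}$, $|H|<n$ and $|\nu_H(e_t)|\geq\kappa/2$. This family is finite.

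Given $F\notin\mathcal{F}$ with $|F|\leq n$, take a maximal member $H$ of $\mathcal{F}$ contained in $F$. Then $|\nu_H(e_t)|<\kappa/2$ for $t\in F\setminus H$. So, for $\psi\in B(\phi,\delta)$,
\[
d_F(\psi)\leq d_H(\psi)+2\delta+\tfrac12\kappa|F\setminus H|\leq d_H(\psi)+\kappa|F\setminus H|.
\]
Thus the inequality for $H$ implies the one for $F$, proving the claim.

The inequalities indexed by $\mathcal{F}$ define a set that is invariant under $(I_\zeta+E')^\perp$ for some finite-dimensional $E'$. By the inductive hypothesis, $R_n\cap D'\cap B(\phi,\delta)$ is tame for all $D'\in\mathcal{D}$ and all finitely supported $\phi$. Lemma \ref{lem_balls}, applied to a constant sequence, shows that $R_n\cap D'$ is tame for all $D'\in\mathcal{D}$. A second application, with $T_n=R_n\cap D$, shows that $C$ is tame.
\end{proof}

For case (2) we use random sampling, as in Maurey's empirical method. Let $\mathcal{V}$ be a VC class and let $\eta>0$. The theorem of Vapnik and Chervonenkis \cite{vc} provides $N$ with the following property. For every countably supported probability measure $\mu$, the empirical measure of an independent sample of size at least $N$ is within $\eta$ of $\mu$ on all members of $\mathcal{V}$, with probability at least $\frac23$.

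\begin{proof}[Proof of Theorem \ref{thm_CK} (2)]
Let $\mathcal{V}$ be the given class. By the theorem just quoted and Chebyshev's inequality, there are integers $N_n$ with the following property. For every probability measure $\mu$ on $K$ and every $x\in\Omega$, some probability measure with at most $N_n$ atoms is within $1/n$ of $\mu$ at $x$ and on all members of $\mathcal{V}$.

Let $p$ be a norm with dual ball $C$, and let $\delta>0$. Let $W_n$ be the set of measures $\phi$ with at most $n+2N_n$ atoms for which some $\psi\in C$ satisfies
\[
\n{\phi-\psi}\leq2\delta\qquad\text{and}\qquad|\phi(V)-\psi(V)|\leq\delta/n\quad(V\in\mathcal{V}).
\]
By Lemma \ref{lem_atoms}, $g_n=s_{W_n}+\delta/n$ belongs to $\cS$. These functions are equi-Lipschitz, and $g_n\leq p+3\delta$ on $\Omega$. Also $\limsup_ng_n\leq p$ on the span of the indicator functions of members of $\mathcal{V}$, and hence everywhere.

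Given $x\in\Omega$, take $\psi\in C$ with $\psi(x)=p(x)$. For large $n$ we can write $\psi=\psi_0+\tau_1-\tau_2$, where $\psi_0$ has at most $n$ atoms, $\tau_1,\tau_2\geq0$ and $\n{\tau_1}+\n{\tau_2}\leq\delta$. Replace each $\tau_i$ by a measure of the same mass with at most $N_n$ atoms, chosen as above. This gives $\phi\in W_n$ with $\phi(x)\geq p(x)-\delta/n$, so $g_n(x)\geq p(x)$. Lemmas \ref{lem_seq} and \ref{lem_norm} finish the proof.
\end{proof}

\begin{example}
Case (2) applies to $K=[0,\alpha]$ for every ordinal $\alpha$, which answers \cite[Problem 6.1]{st} with $C^\infty$ in place of $C^1$. The initial intervals form a VC class. The functions $e_\xi=\mathbf{1}_{[0,\xi]}$ and the functionals $e_\xi^*=\delta_\xi-\delta_{\xi+1}$, where $\delta_{\alpha+1}=0$, form a strong M-basis. Indeed, each $x\in C(K)$ has countable range, so it is a uniform limit of finitely valued continuous functions $\varphi\circ x$ with $\varphi(0)=0$. Each of these is a finite linear combination of vectors $e_\xi$ with $\xi\in\supp x$.

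Case (2) also covers the compact trees in Theorem \ref{thm_st} (2). They are $\sigma$-discrete, and their cones $\{t:s\preccurlyeq t\}$ are clopen and pairwise nested or disjoint. So the cones form a VC class, and their indicator functions span a dense subalgebra.
\end{example}

We finish with what remains of the general question. By the results above, a counterexample would have to contain $c_0$ and could not be WLD.

\begin{prob}
Let $k\geq2$ and let $X$ admit a $C^k$-smooth norm. Can every norm on $X$ be approximated by $C^k$-smooth norms? In particular, as asked in \cite{hh}, is this so for $C(K)$ whenever $K$ is $\sigma$-discrete?
\end{prob}

\end{document}
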